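\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\begin{flushright}$\Box$\end{flushright}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ft}{{\mathfrak t}}

\title{Generic absence of cusp forms for unitary local systems on
hyperbolic manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider unitary local systems of rank one which are trivial on a
cusp of a hyperbolic manifold of finite volume. On a surface with at
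least four cusps, a generic one has no cusp form. Every non-compact
hyperbolic threefold of finite volume has a finite covering with a family
of them whose generic member has no eigenvalue in the continuous spectrum.
Thus Weyl's law fails unconditionally for these local systems, as the work
of Phillips and Sarnak predicts, and the Selberg factor of the Ruelle
L-function has no non-real zero on its critical line.
\end{abstract}

\section{Introduction}

In \cite{Sug} Sugiyama took the Ruelle L-function
\[
 R_\chi(z)=\prod_\gamma\bigl(1-\chi(\gamma)e^{-zl(\gamma)}\bigr)
\]
of a unitary character on a cusped hyperbolic threefold as the geometric
counterpart of a zeta function of number theory. He compared the part of
its divisor which comes from eigenvalues with the essential zeros of the
Riemann zeta function, and the part which comes from the cusp with the
trivial zeros. Selfadjointness of the Laplacian then becomes a Riemann
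hypothesis. This comparison presupposes that there are many eigenvalues.
We will show that, for the Laplacian on functions, there may be only
finitely many.\\

Let us first recall the problem. Let $X=\Gamma\backslash{\mathbb H}^{d+1}$ be
a non-compact hyperbolic manifold of finite volume whose cusp sections
are tori, and let $\chi$ be a unitary character of $\Gamma$. A cusp is
{\it open} for $\chi$ if $\chi$ is trivial on its fundamental group. If no
cusp is open, the twisted Laplacian $\Delta_\chi$ on functions has discrete
spectrum. Otherwise it has the continuous spectrum $[d^2/4,\infty)$ and
finitely many eigenvalues below it (\cite{LP}, \cite{Ven}, \cite{EGM}).
A {\it cusp form} is a nonzero $L^2$-eigenfunction whose constant term
vanishes at every open cusp. Every eigenvalue in $[d^2/4,\infty)$ belongs
to a cusp form.

Selberg proved that the cusp forms of a congruence subgroup obey Weyl's
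law, and he expected this to be a general phenomenon. Phillips and
Sarnak were led to the opposite conjecture, that a generic deformation
leaves only finitely many cusp forms unless a symmetry protects them.
They studied deformations of the group in \cite{PS1} and of the character
in \cite{PS2}; see \cite{Sar} for a survey. The known failures of Weyl's
law depend on unproved bounds for the multiplicities of eigenvalues
(\cite{PS2}, \cite{Wol}, \cite{Jud}, \cite{Luo}). The dissolving of
individual cusp forms under a change of character is studied in \cite{BV}
and \cite{PR}. Unconditional absence of embedded eigenvalues is known for
generic perturbations to variable curvature (\cite{CdV}), and for the Neumann
problem on a generic hyperbolic triangle with a cusp (\cite{HJ}). Such a
triangle is not the fundamental domain of a lattice. To our knowledge
Weyl's law has not been disproved for any lattice with a unitary
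character.\\

We say that a property holds for a {\it generic} point of a torus if it
holds outside a countable union of compact null sets. The exceptional set is
then both null and meagre.

\begin{thm}\label{A}
Let $X$ be a non-compact hyperbolic threefold of finite volume. There are a
finite covering $X'$ and a two dimensional torus $\T$ of unitary characters
of $\pi_1(X')$, all trivial on a fixed cusp, such that $\Delta_\chi$ has no
eigenvalue in $[1,\infty)$ for generic $\chi\in\T$.
In particular $X$ carries a unitary local system whose Laplacian has only
finitely many eigenvalues.
\end{thm}

Often no covering is needed. We set
\[
 \E=\{\,d^2/4-(n+\tfrac12)^2\mid n=0,1,2,\dots\}.
\]
This set lies below $d^2/4$. It has no positive element if $d=1$, and its
only positive element is $3/4$ if $d=2$.

\begin{thm}\label{B}
Let $X$ have dimension $d+1\geq2$, and let $\T$ be a closed connected group
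of unitary characters of $\Gamma$. Let $\T_j\subset\T$ consist of the
characters which are trivial on the $j$-th cusp. Suppose that
\begin{enumerate}
\item $\T_j=\T$ for some $j$,
\item $\T_j$ has codimension $d$ for some $j$,
\item those $\T_j$ which differ from $\T$ are connected, and there is no
inclusion between two of them with different indices.
\end{enumerate}
Then for generic $\chi\in\T$ there is no cusp form with eigenvalue outside
$\E$. In particular $\Delta_\chi$ has no eigenvalue in $[d^2/4,\infty)$.
\end{thm}

\begin{cor}\label{C}
\begin{enumerate}
\item Let $X$ be an orientable hyperbolic surface of finite area with at
least four cusps. A generic unitary character which is trivial on a given
cusp has no cusp form at all.
\item Let $X$ be the complement of a chain link with at least five
components. A generic unitary character which is trivial on a given cusp
has no eigenvalue in $[1,\infty)$.
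\end{enumerate}
\end{cor}

The next corollary concerns zeta functions and Iwasawa towers. Its second part is a
statement about lattices with trivial coefficients. Let $Z_\chi(s)$ be the
Selberg zeta function, normalized so that $s$ corresponds to the eigenvalue
$s(d-s)$. Let $X_N$ be the abelian covering whose characters are the
$N$-torsion points of $\T$. For $N=p^n$ these coverings form a
$\Z_p^{\dim\T}$-tower.

\begin{cor}\label{D}
Let $(X,\T)$ be as in Theorem \ref{B}, or be the pair $(X',\T)$ of Theorem \ref{A}.
\begin{enumerate}
\item If $d\leq2$, then for generic $\chi\in\T$ the function $Z_\chi(s)$ has
no non-real zero on the line ${\rm Re}\,s=d/2$.
\item For each fixed $L$, the number of eigenvalues of $X_N$ in $[d^2/4,L]$ is
$o({\rm vol}\,X_N)$ as $N\to\infty$.
\end{enumerate}
\end{cor}

Here is the idea. Suppose a cusp form survives along a line of characters.
We follow it to a point where another cusp opens. The vanishing of its
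constant terms overdetermines the problem, and this forces the eigenvalue to
be a Puiseux series in the parameter. But the Bessel function in the opening
cusp has monodromy. After turning around the opening point the solution would
carry a nonzero flux, which Green's formula forbids. Hence the Fourier
coefficient which is about to become a constant term vanishes identically.
Every Fourier coefficient at a suitable cusp becomes a constant term for
some character, so the form is zero.

The truncation which we use is a variant of that of Lax--Phillips and Colin
de Verdi\`ere (\cite{LP}, \cite{CdV}). Following an eigenvalue into a
degeneration is the strategy of \cite{Wol}, \cite{Jud} and \cite{HJ}. The
opening of a cusp in a family of characters was analysed by Selberg
\cite{Sel} and by Bruggeman, Fraczek and Mayer \cite{BFM}. What we add is the
monodromy argument and its repetition for all Fourier coefficients.

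We do not prove the conjecture of Phillips and Sarnak for the trivial
character and deformations in Teichm\"uller space. On a manifold with only one
cusp, the local systems which we obtain have rank greater than one.

\section{A spectral decomposition and a truncation}

Write $X$ as the union of a compact core $X_c$ and disjoint cusps
\[
 C_j=(\R^d/\Lambda_j)\times[1,\infty),\qquad ds^2=\frac{dx^2+dy^2}{y^2}.
\]
Fix a linear subspace $\ft$ of $H^1(X,\R)$. We represent $\theta\in\ft$ by a
closed form $\omega_\theta$ which depends linearly on $\theta$ and equals
$\langle\theta_j,dx\rangle$ on $C_j$, with $\theta_j\in\R^d$. The Laplacian of
the character $\chi_\theta=e^{2\pi i\theta}$ is unitarily equivalent to
\[
 \Delta_\theta=d_\theta^*d_\theta,\qquad d_\theta=d+2\pi i\,\omega_\theta,
\]
acting on functions on $X$.

A {\it mode} is a pair $\alpha=(j,\xi)$ with $\xi$ in the dual lattice of
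$\Lambda_j$. Let $u_\alpha(y)$ be the Fourier coefficient of $u|_{C_j}$ with
respect to the normalized exponential of frequency $\xi$, and put
\[
 k_\alpha(\theta)=2\pi|\xi+\theta_j|.
\]
If $\Delta_\theta u=\lambda u$, then
\begin{equation}\label{ode}
 -y^{d+1}(y^{1-d}u_\alpha')'+k_\alpha^2y^2u_\alpha=\lambda u_\alpha .
\end{equation}
We always write $\lambda=d^2/4-\nu^2$. If $k_\alpha>0$, the solutions of
(\ref{ode}) in $L^2(y^{-d-1}dy)$ are the multiples of $y^{d/2}K_\nu(k_\alpha y)$.
If $k_\alpha=0$, the cusp $C_j$ is open and $u_\alpha$ is the constant term
there. In this case no nonzero solution is square integrable when $\lambda\geq d^2/4$.

Let $\cO$ be the set of cusps on which all of $\ft$ vanishes, and let
$F_0=\{(j,0)\mid j\in\cO\}$. For a mode $\alpha\notin F_0$ the set
\[
 W_\alpha=\{\theta\in\ft\mid k_\alpha(\theta)=0\}
\]
is either empty or a proper affine subspace. In the latter case we call it a
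{\it wall}. The walls form a locally finite family. Off the walls, the open
cusps are exactly those of $\cO$.\\

Let $F$ be a finite set of modes. We {\it truncate} a function by discarding
its coefficients $u_\alpha$, $\alpha\in F$, on $y>1$. The truncations of square
integrable functions form the Hilbert space
\[
 H_F=L^2(X_c)\oplus\bigoplus_{\alpha\notin F}L^2\bigl((1,\infty),y^{-d-1}dy\bigr).
\]
For $u\in H^1(X_c)$ let $\ell_\alpha(u)$ be the $\alpha$-th Fourier coefficient of
its boundary value. Let $V_F\subset H_F$ consist of the elements such that
$u_\alpha(1)=\ell_\alpha(u)$ for $\alpha\notin F$ and
\[
 \|u\|_{V_F}^2=\|u\|^2_{H^1(X_c)}+\sum_{\alpha\notin F}\int_1^\infty
 \bigl(|u_\alpha'|^2+(1+|\xi|^2)|u_\alpha|^2\bigr)y^{1-d}dy<\infty .
\]
On $V_F$ we have the bounded Hermitian form
\[
 q_\theta(u,v)=\int_{X_c}\langle d_\theta u,d_\theta v\rangle+
 \sum_{\alpha\notin F}\int_1^\infty\bigl(u_\alpha'\overline{v_\alpha'}
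 +k_\alpha(\theta)^2u_\alpha\overline{v_\alpha}\bigr)y^{1-d}dy,
\]
which is a quadratic polynomial in $\theta$. We say that $F$ is {\it
admissible} at $\theta$ if it contains every mode with $k_\alpha(\theta)=0$. An
$L^2$-eigenfunction is {\it $F$-cuspidal} if $u_\alpha=0$ for all $\alpha\in F$.
Off the walls, the cusp forms are the $F_0$-cuspidal eigenfunctions.

\begin{lm}\label{trunc}
Suppose $F$ is admissible at $\theta$.
\begin{enumerate}
\item The inclusion $V_F\subset H_F$ is compact, and $q_\theta(u,u)+\|u\|^2$ is
equivalent to $\|u\|_{V_F}^2$. Hence $q_\theta$ defines a selfadjoint operator
$P_F(\theta)$ with compact resolvent.
\item The solutions of $\Delta_\theta u=\lambda u$ on $X$ whose truncations lie
in $V_F$ correspond bijectively to the pairs $(u,b)\in V_F\oplus\C^F$ with
\begin{equation}\label{weak}
 q_\theta(u,v)-\lambda(u,v)=\sum_{\alpha\in F}b_\alpha\overline{\ell_\alpha(v)}
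 \qquad\mbox{for all }v\in V_F.
\end{equation}
Here $b_\alpha=u_\alpha'(1)$. Every $L^2$-eigenfunction is such a solution.
\item The $F$-cuspidal eigenfunctions are the eigenvectors of $P_F(\theta)$
with $\ell_\alpha(u)=0$ for all $\alpha\in F$.
\end{enumerate}
\end{lm}
\pf The $L^2$-norm of $u\in V_F$ on $y>Y$ is at most $Y^{-1}\|u\|_{V_F}$, so
Rellich's theorem gives the compactness. By admissibility $k_\alpha^2$ is
comparable to $1+|\xi|^2$ for $\alpha\notin F$. This proves the first assertion.

Given a solution of (\ref{weak}), define $u_\alpha$ for $\alpha\in F$ to be the
solution of (\ref{ode}) with $u_\alpha(1)=\ell_\alpha(u)$ and
$u_\alpha'(1)=b_\alpha$. Integration by parts shows that the resulting function
is a weak solution on $X$, hence a smooth one. The same computation gives the converse,
because the truncations of compactly supported smooth functions are dense in
$V_F$. An $L^2$-eigenfunction has $d_\theta u\in L^2$, so its truncation lies in
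$V_F$. Finally, $u_\alpha=0$ if and only if $\ell_\alpha(u)=b_\alpha=0$, which gives
the third assertion.
\epf

Now let $\theta(t)=\theta^0+t\eta$ be a line in $\ft$. We write $q_t$ and
$P_F(t)$ for $q_{\theta(t)}$ and $P_F(\theta(t))$, and we extend the polynomial
$q_t$ to complex $t$. Suppose $F$ is admissible on an open interval $I$. By an
{\it $F$-cuspidal branch} on $I$ we mean a pair of real analytic maps
$\lambda:I\to\R$ and $u:I\to V_F$, with $u\not\equiv0$, such that
\[
 P_F(t)u(t)=\lambda(t)u(t),\qquad \ell_\alpha(u(t))=0\quad(\alpha\in F).
\]
We call it {\it exceptional} if $\lambda$ is a constant belonging to $\E$.

\begin{lm}\label{select}
Let $\beta\notin F$. The following are equivalent.
\begin{enumerate}
\item For uncountably many $t\in I$ there is an $F$-cuspidal eigenfunction of
$\Delta_{\theta(t)}$ with eigenvalue outside $\E$ and $u_\beta\neq0$.
\item There is a non-exceptional $F$-cuspidal branch on $I$ with
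$u_\beta\not\equiv0$.
\end{enumerate}
\end{lm}
\pf The second condition implies the first by analyticity. Assume the first.
By Lemma \ref{trunc}, $P_F(t)$ is a selfadjoint holomorphic family of type (B)
with compact resolvent. The theorem of Rellich and Kato (\cite{Kato}, VII,
Theorem 3.9 and Remark 4.22) provides analytic eigenvalues $\mu_n(t)$ and an
analytic orthonormal basis of eigenvectors $\phi_n(t)$ on all of $I$. The
$\phi_n$ are also analytic in $V_F$, since
$\phi_n=(\mu_n+1)(P_F+1)^{-1}\phi_n$.

Two different functions $\mu_n$ agree only on a countable set. So there is one
of them, say $\lambda$, such that for uncountably many $t$ the given
eigenfunction is a combination $\sum c_n\phi_n(t)$ over the finitely many $n$
with $\mu_n\equiv\lambda$. The conditions $\ell_\alpha=0$, $\alpha\in F$, form a finite
linear system for $(c_n)$ with analytic coefficients. By Cramer's rule it has
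finitely many analytic solutions on $I$ whose values span its solution space
outside a discrete set. One of them has $u_\beta\not\equiv0$, and this is the
required branch.
\epf

\section{Scattering terms}

The preimage of the cusps in ${\mathbb H}^{d+1}$ is a disjoint union of
horoballs. Choose one of them, $B_j$, over $C_j$, and let $\Gamma_j$ be its
stabilizer. Suppose $\chi$ is trivial on $\Gamma_j$. For $B=gB_j$ put
$\chi(B)=\chi(g)$. The Eisenstein series is
\[
 E_j(z,s)=\sum_{B\in\Gamma B_j}\chi(B)e^{-s\,\delta(z,B)},\qquad s>d,
\]
where $\delta$ is the signed distance. It is an eigenfunction with eigenvalue
$s(d-s)$. It is square integrable apart from the term $y^s$ in $C_j$.

Let $C_i$ be another open cusp, and take coordinates with $B_i=\{y\geq1\}$. A
horoball $B$ with center $x_B$ and Euclidean diameter $h_B$ satisfies
\[
 e^{-\delta(z,B)}=\frac{h_By}{y^2+|x-x_B|^2},\qquad e^{-\delta(B_i,B)}=h_B .
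\]
Integrating over $x$, we find that the constant term of $E_j$ at $C_i$ is
$y^{d-s}\varphi_{ij}(s,\chi)$ times a positive number which depends only on $i$ and $s$, where
\begin{equation}\label{phi}
 \varphi_{ij}(s,\chi)=\sum_{B\in\Gamma_i\backslash\Gamma B_j}\chi(B)e^{-s\,\delta(B_i,B)}.
\end{equation}
This series converges absolutely for $s>d$. The same is true for $i=j$ when
the term $B=B_i$ is omitted.

Let $J(\theta)$ be the set of cusps outside $\cO$ which are open for
$\chi_\theta$. We say that $\theta$ is {\it coupled} if, for some $s>d$, the matrix
\[
 \bigl(\varphi_{ij}(s,\chi_\theta)\bigr)_{i\in\cO,\ j\in J(\theta)}
\]
is injective on $\C^{J(\theta)}$. Points off the walls are trivially coupled.

\begin{lm}\label{inj}
Let $\theta$ be coupled, with $s$ as above, and let $F$ be the set of modes with
$k_\alpha(\theta)=0$. Let $u$ be a solution of $\Delta_\theta u=s(d-s)u$ whose
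truncation lies in $V_F$. If $u_\alpha=0$ for all $\alpha\in F_0$, then $u=0$.
\end{lm}
\pf Regard $u$ as a $\chi_\theta$-automorphic function. Let $v_j$ be the
coefficient of $y^s$ in its constant term at $j\in J(\theta)$. Then
$u-\sum v_jE_j$ is square integrable and has a negative eigenvalue, so it is
zero. Comparing the constant terms at $\cO$, we obtain
$\sum_j\varphi_{ij}v_j=0$ for all $i\in\cO$. Hence every $v_j$ vanishes.
\epf

We will use the following two conditions on $\ft$.
\begin{enumerate}
\item[(A)] For some cusp, say $C_1$, the map $\theta\mapsto\theta_1$ sends $\ft$
onto $\R^d$.
\item[(B)] On each wall, almost every point is coupled. Here we use the Lebesgue measure
of the wall itself.
\end{enumerate}

\begin{prop}\label{hom}
Under the assumptions of Theorem \ref{B}, the Lie algebra $\ft$ of $\T$ satisfies
{\rm (A)} and {\rm (B)}.
\end{prop}
\pf The second assumption is (A). Let $W$ be a wall belonging to the cusp
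$j$. Since $\T_j$ is connected, $\theta\mapsto\chi_\theta$ maps $W$ onto $\T_j$ as
a covering. For another cusp $k\notin\cO$, the group $\T_j\cap\T_k$ is a proper
closed subgroup of $\T_j$, hence a null set. Thus $J(\theta)=\{j\}$ for almost every
$\theta\in W$.

By the first assumption there is a cusp $i\in\cO$. Let $\delta_0$ be the least
distance occurring in (\ref{phi}). As $s\to\infty$,
\[
 e^{s\delta_0}\varphi_{ij}(s,\chi)\longrightarrow\sum_{\delta(B_i,B)=\delta_0}\chi(B).
\]
The limit is a trigonometric polynomial on $\T_j$ which is positive at the
trivial character. So it is nonzero almost everywhere.
\epf

\section{The monodromy at an opening cusp}

The function ${\mathcal K}(\zeta,\lambda)=K_\nu(e^\zeta)$ is entire in $\zeta$ and in
$\nu$. It is even in $\nu$, so it is entire in $\lambda$. For an integer $m\geq1$ put
\[
 \sigma_m(\lambda)=\frac{\sin 2m\pi\nu}{\sin\pi\nu}.
\]
This is a nonzero entire function of $\lambda$. The zeros of
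$\sigma_1=2\cos\pi\nu$ are exactly the points of $\E$.

\begin{lm}\label{flux}
If $\lambda$ is real and ${\rm Im}\,\zeta=m\pi$, then
\[
 {\rm Im}\,\bigl(\overline{\mathcal K}\,\partial_\zeta{\mathcal K}\bigr)(\zeta,\lambda)
 =-\frac\pi2\,\sigma_m(\lambda).
\]
\end{lm}
\pf By continuity we may assume $\nu\notin\Z$. Put $\zeta=x+im\pi$ and
$f_\pm(x)={\mathcal K}(x\pm im\pi,\lambda)$. Since ${\mathcal K}$ is real on the real
axis, $f_-=\overline{f_+}$. We have
\[
 f_\pm(x)=\frac{\pi}{2\sin\pi\nu}\bigl(e^{\mp im\pi\nu}I_{-\nu}(e^x)
 -e^{\pm im\pi\nu}I_\nu(e^x)\bigr).
\]
The Wronskian of $I_{-\nu}(e^x)$ and $I_\nu(e^x)$ with respect to $x$ is
$(2/\pi)\sin\pi\nu$. Therefore $f_-f_+'-f_-'f_+=-i\pi\sigma_m(\lambda)$.
\epf

We recall a standard consequence of the Schur complement formula.

\begin{fact}\label{fred}
Near each point of its domain, a holomorphic family of Fredholm operators has
the same kernel dimension as some holomorphic family of finite matrices. In
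particular, over a connected open subset of $\C$, the dimension of the kernel equals its
minimum outside a discrete set.
\end{fact}

The next proposition is the heart of the paper.

\begin{prop}\label{key}
Let $\theta(t)=\theta^0+t\eta$ be a line which is not contained in a wall, and
suppose $\theta^0$ is coupled. Let $G$ be the set of modes whose walls contain
$\theta^0$. Let $F\supset F_0$ be disjoint from $G$ and admissible on
$(0,\epsilon)$, and let $(\lambda,u)$ be a non-exceptional $F$-cuspidal branch on
$(0,\epsilon)$. Then $u_\alpha\equiv0$ for every $\alpha\in G$.
\end{prop}
\pf For $\alpha\in G$ we have $k_\alpha=a_\alpha|t|$ with $a_\alpha>0$. We argue in three
steps.\\

{\it Step 1. The eigenvalue has a limit as $t\downarrow0$.} Differentiating the
eigenvalue equation gives
\[
 \lambda'(t)\|u(t)\|^2=(\partial_tq_t)(u(t),u(t)).
\]
The modes of $G$ contribute nonnegative terms to the right hand side. For
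$\alpha\notin F\cup G$ the numbers $k_\alpha$ are uniformly bounded away from zero on
$[0,\epsilon/2]$, so $|\partial_tk_\alpha^2|\leq Ck_\alpha^2$ there. The contribution
of $X_c$ is at most $C\|d_\theta u\|\,\|u\|$ in absolute value. Hence
$\lambda'\geq-C(\lambda+1)$ on $(0,\epsilon/2]$. The positive function
$e^{Ct}(\lambda+1)$ is therefore nondecreasing, and $\lambda(t)$ has a finite limit
$\lambda_0$ as $t\downarrow0$.\\

{\it Step 2. The eigenvalue is a Puiseux series.} The set $F_0\cup G$ is
admissible for all small real $t$, including $t=0$. Put $V=V_{F_0\cup G}$ and let
$V^*$ be its antidual. Define $A(t,\lambda):V\to V^*$ by
\[
 \langle A(t,\lambda)w,v\rangle=q_t(w,v)-\lambda(w,v).
\]
By Lemma \ref{trunc}, $A(t,-1)$ is invertible for small complex $t$, and
$A(t,\lambda)$ differs from it by a compact operator. Thus
\[
 {\mathcal A}(t,\lambda):V\oplus\C^G\to V^*\oplus\C^{F_0},\qquad
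 (w,b)\mapsto\Bigl(Aw-\sum_{\alpha\in G}b_\alpha\overline{\ell_\alpha},\
 (\ell_\alpha w)_{\alpha\in F_0}\Bigr)
\]
is a holomorphic Fredholm family for small $t\in\C$ and all $\lambda\in\C$. For
real $t$ its kernel consists of the solutions of $\Delta_{\theta(t)}w=\lambda w$
whose truncations lie in $V$ and whose $F_0$-coefficients vanish. Nothing is
required of the modes of $G$.

By Lemma \ref{inj}, ${\mathcal A}(0,\lambda)$ is injective for one value of $\lambda$.
By Fact \ref{fred} it is injective outside a discrete set. Take a matrix family
for ${\mathcal A}$ near $(0,\lambda_0)$. Then ${\mathcal A}$ is non-injective exactly where
all the minors expressing injectivity vanish. So one of these minors is a holomorphic
function $D(t,\lambda)$ with $D(0,\cdot)\not\equiv0$ which vanishes wherever ${\mathcal A}$ has a kernel.

Our branch gives a nonzero element of $\ker{\mathcal A}(t,\lambda(t))$ for all small
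$t>0$ outside a discrete set. Hence $D(t,\lambda(t))=0$ for all small $t>0$. By the
Weierstrass preparation theorem and Puiseux's theorem, the zeros of $D(t,\cdot)$
near $\lambda_0$ are given by finitely many convergent Puiseux series. The analytic
function $\lambda$ must coincide with one of them. Thus
\[
 \lambda(t)=\Lambda(t^{1/p})\qquad\mbox{for small }t>0,
\]
where $p\geq1$ is an integer and $\Lambda$ is holomorphic near $0$.\\

{\it Step 3. We turn around $t=0$.} For $z$ in a half plane
$\Pi=\{{\rm Re}\,z<z_0\}$ put
\[
 t=e^z,\qquad\lambda=\Lambda(e^{z/p}).
\]
For $\alpha\in G$ define holomorphic functions on $\Pi$ by
\[
 g_\alpha(z)={\mathcal K}(z+\log a_\alpha,\lambda),\qquad
 h_\alpha(z)=\frac d2\,g_\alpha(z)+(\partial_\zeta{\mathcal K})(z+\log a_\alpha,\lambda).
\]
For real $z$ these are the value and the derivative of
$y^{d/2}K_\nu(a_\alpha ty)$ at $y=1$. Consider the following system for $(w,c)\in V\oplus\C^G$:
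\begin{equation}\label{sys}
 A(t,\lambda)w=\sum_{\alpha\in G}c_\alpha h_\alpha\overline{\ell_\alpha},\qquad
 \ell_\alpha w=0\ \ (\alpha\in F_0),\qquad
 \ell_\alpha w=c_\alpha g_\alpha\ \ (\alpha\in G).
\end{equation}
Let $S(z)$ be its solution space, and $S_0(z)$ the subspace where $c=0$. Both
are kernels of holomorphic Fredholm families on $\Pi$. So outside a discrete
set $Z\subset\Pi$ they have constant dimensions $\kappa$ and $\kappa_0$.

Put $m=2p$ if $\lambda$ is not constant, and $m=1$ if it is constant. In either
case $t$ and $\lambda$ are real on the line ${\rm Im}\,z=m\pi$. Since the branch is
not exceptional, this line contains a point $z\notin Z$ with
$\sigma_m(\lambda)\neq0$. Let $(w,c)\in S(z)$ for this $z$. The number
\[
 q_t(w,w)-\lambda\|w\|^2=\sum_{\alpha\in G}|c_\alpha|^2h_\alpha\overline{g_\alpha}
\]
is real. By Lemma \ref{flux} its imaginary part is
$-\frac\pi2\sigma_m(\lambda)\sum|c_\alpha|^2$. Hence $c=0$, and so $\kappa=\kappa_0$.

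It follows that $S(z)=S_0(z)$ for every $z\notin Z$, in particular for real $z\notin Z$. For real $z$ the function
$u(e^z)$ is square integrable, so $u_\alpha=c_\alpha y^{d/2}K_\nu(a_\alpha ty)$ for
$\alpha\in G$. By Lemma \ref{trunc} it gives an element of $S(z)$. Therefore
$u_\alpha(t)=0$ for all small $t>0$ outside a discrete set. By analyticity this holds
for all $t\in(0,\epsilon)$.
\epf

\section{The generic character}

\begin{lm}\label{cpt}
Let $Q\subset\ft$ be a compact set disjoint from the walls, and let $R\subset\R$ be
compact. The triples $(\theta,\lambda,u)\in Q\times R\times H_{F_0}$ in which $u$ is a
cusp form of $\Delta_\theta$ with eigenvalue $\lambda$ and norm one form a compact
set.
\end{lm}
\pf These $u$ are bounded in $V_{F_0}$. Any sequence of them has a subsequence which
converges weakly in $V_{F_0}$ and strongly in $H_{F_0}$. The conditions of Lemma
\ref{trunc} (3) pass to the limit.
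\epf

\begin{thm}\label{main}
Suppose $\ft$ satisfies {\rm (A)} and {\rm (B)}. Then, outside a countable union
of compact null sets in $\ft$, the operator $\Delta_\theta$ has no cusp form with
eigenvalue outside $\E$.
\end{thm}
\pf The union of the walls is closed and null, so we may disregard it. For a mode
$\beta$ of $C_1$, let $Y_\beta$ be the set of $\theta$ off the walls which have a cusp
form with eigenvalue outside $\E$ and $u_\beta\neq0$. A cusp form cannot vanish on
all of $C_1$, because the corresponding automorphic function is real analytic. So it is
enough to treat each $Y_\beta$. By Lemma \ref{cpt} it is a countable union of
compact sets. We must show that it is null.

By (A) the set $W_\beta$ is a wall, and by (B) it contains a coupled point
$\theta^0$. Consider the rays
\[
 \theta(t)=\theta^0+t\eta,\qquad t\geq0,\quad|\eta|=1.
\]
The points of a wall $W$ which are not coupled lie in a null subset $U$ of $W$.
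Since $\dim W<\dim\ft$, the image of $U\times(0,\infty)$ under
$(\theta,r)\mapsto\theta^0+r(\theta-\theta^0)$ is null in $\ft$. Hence for almost
every $\eta$ the ray consists of coupled points and is not contained in a wall.
By Fubini's theorem it suffices to show that such a ray meets $Y_\beta$ in a
countable set.

Let $0=t_0<t_1<\cdots$ be the parameters at which the ray meets walls. If there
are only finitely many, we add $\infty$ at the end. Let $G_i$ be the set of modes
whose walls contain $\theta(t_i)$. These finite sets are disjoint, and
$\beta\in G_0$. Suppose the interval $(t_n,t_{n+1})$ contains uncountably many
parameters of $Y_\beta$. For $0\leq i\leq n$ put
\[
 F^i=F_0\cup G_{i+1}\cup\dots\cup G_n,\qquad I_i=(t_i,t_{n+1}).
\]
Then $F^i$ is admissible on $I_i$. We claim that there is a non-exceptional
$F^i$-cuspidal branch on $I_i$ with $u_\beta\not\equiv0$.

For $i=n$ this follows from Lemma \ref{select}. Suppose it holds for some $i\geq1$. By
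Proposition \ref{key}, applied at $\theta(t_i)$, the coefficients of the branch at
the modes of $G_i$ vanish. So the branch consists of $F^{i-1}$-cuspidal
eigenfunctions. Lemma \ref{select}, applied to $F^{i-1}$ on the larger interval
$I_{i-1}$, gives the claim for $i-1$.

Finally we apply Proposition \ref{key} to the branch for $i=0$. Since $\beta\in G_0$,
we obtain $u_\beta\equiv0$. This is a contradiction.
\epf

\begin{remark}{\rm
Condition (B) cannot be omitted. Let $X$ be the sphere with three cusps, and let
$\ft$ be the line of classes which vanish on $C_0$. This is the family of characters of
$\Gamma_0(4)$ considered in \cite{Sel} and \cite{BFM}. The reflection $\iota$ which
preserves $C_0$ and exchanges $C_1$ and $C_2$ fixes $\ft$, and we may choose
$\omega_\theta$ to be $\iota$-invariant. Odd functions have no constant term at $C_0$.
So they give infinitely many cusp forms for every $\theta$ off the walls.

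On the other hand, our proof applies to the even functions if every space is replaced
by its $\iota$-invariant part. Only Lemma \ref{inj} has to be checked again. At a
wall $\chi_\theta$ is trivial and the gauge transformation to $\theta=0$ is even. An even
solution as in that lemma is thus a multiple of $E_1+E_2$, whose constant term at
$C_0$ is positive. Hence, for all but countably many $\theta$, every cusp form is odd.}
\end{remark}

\section{A construction of coverings}

In this section $X$ is an orientable non-compact hyperbolic threefold of finite
volume. We use the following results; see also \cite{AFW}.

\begin{fact}\label{top}
\begin{enumerate}
\item Some finite covering of $X$ contains a closed, embedded, orientable,
incompressible surface of genus at least two {\rm(\cite{CLR})}.
\item A finitely generated subgroup of $\Gamma$ is either geometrically finite or a
virtual fiber subgroup {\rm(\cite{Agol}, \cite{CG}, \cite{Can})}. Since $X$ is not
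compact, a virtual fiber subgroup is virtually free.
\item A geometrically finite subgroup of $\Gamma$ is a retract of a subgroup of finite
index {\rm(\cite{Wise}, \cite{CDW})}.
\item For finitely generated subgroups $H$ and $K$ of $\Gamma$, the set $HK$ is closed
in the profinite topology {\rm(\cite{MM})}.
\end{enumerate}
\end{fact}

\begin{lm}\label{piece}
After replacing $X$ by a finite covering, there are a connected submanifold
$N\subset X$ with compact boundary and a map $f:X\to\R^2/\Z^2$ with the following
properties.
\begin{enumerate}
\item $K=\pi_1(N)$ is a finitely generated subgroup of $\Gamma$ whose domain of
discontinuity $\Omega$ is not empty.
\item $f=0$ on $\partial N$. Moreover $N$ contains a cusp on whose fundamental group
$f_*$ has rank two.
\end{enumerate}
\end{lm}
\pf We may assume that $X$ contains a surface $\Sigma$ as in Fact \ref{top} (1). The
group $H=\pi_1(\Sigma)$ is geometrically finite and of infinite index, so its domain of
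discontinuity is not empty. The parabolic fixed points of $\Gamma$ are dense in the sphere. Choose one
of them, $p$, in this domain, and a round disc around $p$ whose $H$-translates are
disjoint. Let $P$ be a subgroup of finite index in the stabilizer $\Gamma_p$ whose
nontrivial elements move the complement of the disc into the disc. By Klein's
combination theorem $H$ and $P$ generate $H*P$. This group is not virtually free, so
it is geometrically finite. After passing to a finite covering it is a retract of
$\Gamma$, and $\Sigma$ lifts to an embedded surface with the same fundamental group.

Compose the retraction with $H*P\to P\simeq\Z^2$. The resulting homomorphism kills $H$. So it is
induced by a map $f$ which vanishes on a closed collar of $\Sigma$. We take the cusps
disjoint from the collar. Remove the interior of the collar, and let $N$ be the component which
contains the cusp of $p$. Since $\Sigma$ is incompressible, $K$ injects into
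$\Gamma$. The manifold $N$ is aspherical and has negative Euler characteristic, so $K$ has
infinite index. It contains $\Z^2$, so it is geometrically finite. Therefore
$\Omega$ is not empty.
\epf

Let $C_1,\dots,C_r$ be the cusps contained in $N$. Choose the horoballs $B_j$ in the
lift of $N$ which is stabilized by $K$. Then $\Gamma_j\subset K$. For each $B\in KB_j$
fix $g_B\in K$ with $B=g_BB_j$. For $\theta\in\R^2/\Z^2$ let $\chi_\theta$ be the character
$\exp(2\pi i\langle\theta,f_*(\cdot)\rangle)$.

Fix $s>2$. For a parabolic fixed point $p$ of $\Gamma$ in $\Omega$, with horoball $B_p$, put
\[
 \psi_{pj}(\theta)=\sum_{B\in KB_j}\chi_\theta(g_B)e^{-s\,\delta(B_p,B)},\qquad 1\leq j\leq r.
\]
Since $K\cap\Gamma_p=1$ and $\Gamma_j\subset K$, different horoballs of $KB_j$ lie in
different $\Gamma_p$-orbits. So this series is dominated by one of the form (\ref{phi}).
In particular it is continuous in $\theta$.

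\begin{lm}\label{uniq}
There is a finite set ${\mathcal P}$ of parabolic fixed points in $\Omega$ such that the
matrix $(\psi_{pj}(\theta))_{p\in{\mathcal P},\,1\leq j\leq r}$ is injective on $\C^r$ for
every $\theta$.
\end{lm}
\pf By compactness of $\R^2/\Z^2$ it is enough to treat a single $\theta$. Suppose
$\sum_jv_j\psi_{pj}(\theta)=0$ for all parabolic fixed points $p\in\Omega$. We must show that $v=0$.

Choose coordinates with $\infty\in\Omega$. The centers $x_B$ of the horoballs of
$\bigcup_jKB_j$ are distinct. They lie in the limit set of $K$, which is bounded. For a
finite $p$ we have
\[
 e^{-\delta(B_p,B)}=\frac{h_{B_p}h_B}{|p-x_B|^2}.
\]
Put $c_B=v_j\chi_\theta(g_B)h_B^s$ for $B\in KB_j$. Then $\sum|c_B|<\infty$, and the smooth
function $\sum_Bc_B|x-x_B|^{-2s}$ on $\Omega\cap\R^2$ vanishes at the parabolic fixed
points. These are dense, so it vanishes identically. The Euclidean Laplacian sends
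$|x|^{-2a}$ to $4a^2|x|^{-2a-2}$. Applying it repeatedly, we obtain
\[
 \sum_Bc_B|x-x_B|^{-2s-2n}=0\qquad(n=0,1,2,\dots).
\]
Choose $x\in\Omega\cap\R^2$ for which the distances $|x-x_B|$ are all different. This
excludes only countably many lines. Consider the finite complex measure on a compact interval which has mass
$c_B|x-x_B|^{-2s}$ at the point $|x-x_B|^{-2}$. All its moments vanish, so it is zero.
Hence all $c_B$ vanish, and $v=0$.
\epf

\begin{prop}\label{cover}
There are a finite covering $X'$ of $X$ and a two dimensional rational subspace $\ft$
of $H^1(X',\R)$ such that $\cO$ is not empty, {\rm (A)} holds, and every point of $\ft$ is
coupled.
\end{prop}
\pf Let $\Gamma'$ be a subgroup of finite index which contains $K$, and let $X'$ be the
corresponding covering. Then $N$ lifts homeomorphically to $X'$. Define
$f':X'\to\R^2/\Z^2$ to be $f$ on this lift and $0$ elsewhere. Let $\ft$ be the pull back
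of $H^1(\R^2/\Z^2,\R)$. It satisfies (A), and every cusp of $X'$ other than the lifted
$C_1,\dots,C_r$ belongs to $\cO$. On $K$ the characters defined by $f'$ agree with the $\chi_\theta$.

We now choose $\Gamma'$. Let $p\in{\mathcal P}$ and $1\leq j\leq r$. Call a $\Gamma_p$-orbit
in $\Gamma B_j$ {\it extraneous} if it does not meet $KB_j$. If the orbit of $gB_j$ is
extraneous, then $g\notin\Gamma_pK$. By Fact \ref{top} (4) there is a normal subgroup
$\Gamma''$ of finite index with $g\notin\Gamma_pK\Gamma''$. For $\Gamma'=K\Gamma''$ this
orbit does not meet $\Gamma'B_j$. In this way we can exclude any finite number of
extraneous orbits at once.

First we exclude the orbit $\{B_p\}$ whenever it occurs. Then each
$p\in{\mathcal P}$ represents a cusp of $\cO$. Next, given $\epsilon>0$, we exclude so many
orbits that, for every $p$ and $j$, the sum of $e^{-s\delta(B_p,B)}$ over the remaining extraneous orbits is less
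than $\epsilon$. Since $\Gamma_j\subset\Gamma'$, a $\Gamma_p$-orbit meets $\Gamma'B_j$ in at
most one orbit of $\Gamma_p\cap\Gamma'$. Hence the series (\ref{phi}) for $X'$, formed
with the horoballs $B_p$ and $B_j$, satisfies
\[
 |\varphi_{pj}(s,\chi_\theta)-\psi_{pj}(\theta)|<\epsilon\qquad
 (p\in{\mathcal P},\ j\in J(\theta)).
\]
By Lemma \ref{uniq} and compactness, the least singular value of $(\psi_{pj}(\theta))$ has a
positive lower bound independent of $\theta$. The same bound holds for any subset of its columns. So for small $\epsilon$ every
$\theta$ is coupled.
\epf

\section{Proofs of the theorems}

{\bf Theorem \ref{B}} follows from Proposition \ref{hom} and Theorem \ref{main}.

For {\bf Theorem \ref{A}} we pass to an orientable covering and apply Proposition
\ref{cover} and Theorem \ref{main}. The representation of $\pi_1(X)$ induced from $\chi$ has
the same spectrum as $\chi$, which gives the last assertion.\\

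\noindent{\bf Proof of Corollary \ref{C}.} Let $\T$ be the group of unitary characters which are trivial on the given
cusp $C_0$. It is dual to the quotient $A$ of $H_1(X,\Z)$ by the image of $C_0$.

For a surface with at least four cusps, $A$ is free abelian, and the classes of any two of
the other cusps are part of a basis. So Theorem \ref{B} applies. The set $\E$ has no positive
element, and $0$ is an eigenvalue only for the trivial character.

A chain link with $n\geq5$ components is hyperbolic (\cite{NR}). Let $\mu_j$, $j\in\Z/n$, be its
meridians. The $j$-th longitude is homologous to $\pm\mu_{j-1}\pm\mu_{j+1}$. So $A$ is free with
basis $\mu_1,\dots,\mu_{n-2}$, and $\mu_{n-1}=\pm\mu_1$ in $A$. The images of the other cusps are
\[
 \langle\mu_1,\mu_2\rangle,\qquad\langle\mu_1,\mu_{n-2}\rangle,\qquad
 \langle\mu_j,\ \mu_{j-1}\pm\mu_{j+1}\rangle\quad(2\leq j\leq n-2).
\]
These are pairwise different direct summands of rank two. So Theorem \ref{B} applies again.
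\epf

\noindent{\bf Proof of Corollary \ref{D}.} The non-real zeros of $Z_\chi$ on the line
${\rm Re}\,s=d/2$ are the points for which $s(d-s)$ is an eigenvalue (\cite{Ven} for $d=1$,
\cite{Fri} for $d=2$). This gives the first assertion.

For the second, let $n(\chi)$ be the number of eigenvalues of $\Delta_\chi$ in $[d^2/4,L]$. The
number for $X_N$ is the sum of $n(\chi)$ over the group $\T[N]$ of $N$-torsion points. By Lemma
\ref{cpt} and Theorem \ref{main}, $n(\chi)$ vanishes outside a closed null subset of $\T$. The
groups $\T[N]$ become equidistributed, so $n(\chi)\neq0$ only for a proportion $o(1)$ of
$\T[N]$. By the Cauchy--Schwarz inequality it remains to bound the mean square of $n(\chi)$
over $\T[N]$.

We use Neumann bracketing along $y=1$, with $\theta$ in a bounded fundamental domain. The
modes with $k_\alpha=0$ do not occur in the eigenfunctions which we count. The core
contributes $O(1)$, and a mode with $k_\alpha^2>L$ contributes nothing. There are $O(1)$ other
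modes. For each of them the potential $k_\alpha^2y^2$ is at most $L$ only on an interval of
length $O(1+\log^+k_\alpha^{-1})$ in the variable $\log y$. So it contributes
$O(1+\log^+k_\alpha^{-1})$ eigenvalues.

Fix bases of the lattices $\Lambda_j$. If $k_\alpha$ is small and nonzero, some basis element
$\gamma$ satisfies $0<|1-\chi(\gamma)|\leq Ck_\alpha$. Hence
\[
 n(\chi)\leq C\Bigl(1+\sum_{\chi(\gamma)\neq1}\bigl|\log|1-\chi(\gamma)|\bigr|\Bigr),
\]
where $\gamma$ runs through these bases. As $\chi$ runs through $\T[N]$, the value $\chi(\gamma)$
is uniformly distributed on a finite group of roots of unity. The sum of $\log^2|1-\zeta|$ over
the $m$-th roots of unity $\zeta\neq1$ is $O(m)$. So the mean square is bounded.
\epf

Let us return to the Riemann hypothesis. For a threefold, Fried's factorization
(\cite{Fried}, see formula (6) of \cite{Sug}) is
\[
 R_\chi(z)=\frac{Z_\chi(z)\,Z_\chi(z+2)}{S_1(z+1)},
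\]
where $S_1$ is the factor attached to $1$-forms. We have not studied $S_1$. For the generic
characters above, the eigenvalues give only finitely many zeros of the numerator, and all of
them are real. The heat trace on the discrete spectrum of functions stays bounded as $t\to0$, so
the Weyl term of the trace formula is balanced entirely by the scattering term. For these
characters the scattering part of the divisor cannot be regarded as the trivial one.

\end{document}
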